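\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\def\e{{\rm e}}
\def\dd{{\rm d}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\sE{\mathsf E}
\def\sX{\mathsf X}
\def\sF{\mathsf F}
\def\sZ{\mathsf Z}
\def\tD{\widetilde\Delta}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Poiseuille flow beyond $\nu^{1/3}$]{Nonlinear Stability of Two-Dimensional Poiseuille Flow beyond the Amplitude $\nu^{1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes equations on $\mathbb T\times\mathbb R$ near the Poiseuille flow $(y^2,0)$. For $s>5/2$, we show that every perturbation with $\|\omega_{\rm in}\|_{H^s}\le c\,\nu^{1/3}\log(\e/\nu)$ undergoes inviscid damping and enhanced dissipation at the rate $\nu^{1/2}$, with constants independent of $\nu$. The best exponent previously known on this domain was $5/8$. At our amplitude the echo interaction is large and cannot be absorbed. Using a one-sided form of the dilation multiplier, we show that it is triangular in the horizontal frequency, up to an error which is a positive power of $\nu$. This allows us to sum the whole echo cascade.
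\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the incompressible Navier--Stokes equations on $\mathbb T\times\mathbb R$ with viscosity $0<\nu\le1$,
\[
\p_tv+v\cdot\nabla v+\nabla P-\nu\Delta v=0,\qquad \nabla\cdot v=0 .
\]
The Poiseuille flow $(y^2,0)$, with pressure $2\nu x$, is a steady solution. If $v=(y^2,0)+u$, then $\omega=\p_xu_2-\p_yu_1$ solves
\begin{equation}\label{eq}
\p_t\omega+y^2\p_x\omega-2u_2-\nu\Delta\omega=-u\cdot\nabla\omega,\qquad \omega|_{t=0}=\omega_{\rm in}.
\end{equation}
The transition threshold problem asks for the largest size $\nu^\gamma$ of the data for which the decay of the linearized equation persists. The following exponents are known to be sufficient in Sobolev spaces.

For the Poiseuille flow on $\mathbb T\times\mathbb R$:
\begin{itemize}
\item $\gamma=\frac34+$, by Coti Zelati, Elgindi and Widmayer \cite{CEW};
\item $\gamma=\frac23$, with a logarithmic loss by Del Zotto \cite{DZ}, and in a weighted space by Liang, Zhai and Zhai \cite{LZZ};
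\item $\gamma=\frac58$, by N.~Zhang \cite{Z}, for vorticity in $H^1_xL^2_y$ and a mean velocity that is small in $H^6$.
\end{itemize}
For other flows and domains:
\begin{itemize}
\item $\gamma=\frac13$ for the Couette flow, by Masmoudi and Zhao \cite{MZ} and Wei and Zhang \cite{WZ1,WZ2};
\item $\gamma=\frac13$ in $H^3$ for the Kolmogorov flow, by Chen, Jia, Wei and Zhang \cite{CJWZ};
\item for the Poiseuille flow in a channel with Navier-slip walls, $\gamma=\frac58$ by X.~Chen \cite{XC}, and $\gamma=\frac13$ in $H^3$ by Li, Luo and Yang \cite{LLY}.
\end{itemize}

The possibility of reaching $\frac13$ on $\mathbb T\times\mathbb R$ is raised in \cite[Section 2.2]{Z}. All the results above with exponent $\frac13$ require a small constant in front of $\nu^{1/3}$. We reach this exponent, and we show that the constant may even grow like $\log(1/\nu)$.

{\bf Notations.}
\begin{enumerate}
\item[1.] We write $f=\sum_kf_k\e^{ikx}$, $\bar f=f_0$, $f_{\neq}=f-\bar f$ and $\langle t\rangle=(1+t^2)^{1/2}$. For a mode $k$ we put $\kappa=\max(|k|,1)$.
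\item[2.] $\|\cdot\|$ is the spatial $L^2$ norm. In $L^pL^q$ the first norm is in time, over the interval under discussion. On the line, $\Lambda_\lambda=(\lambda^2-\p^2)^{1/2}$ and $\|f\|_{H^m_\lambda}=\|\Lambda_\lambda^mf\|$.
\item[3.] $a\lesssim b$ means $a\le Cb$, and $a\lessapprox b$ means $a\le C\log^C(\e/\nu)\,b$, where $C$ depends only on $s$.
\end{enumerate}

\begin{theorem}\label{thm}
Let $s>5/2$. There are $c_*,\delta>0$, depending only on $s$, with the following property. Let $0<\nu\le1$, let $u_{\rm in}\in H^{s+1}$ be divergence free, and assume
\begin{equation}\label{hyp}
\eps:=\|\omega_{\rm in}\|_{H^s}\le c_*\,\nu^{1/3}\log(\e/\nu).
\end{equation}
Then, with $\varpi(t)=\e^{\delta\nu^{1/2}t}$, the global solution of \eqref{eq} satisfies on $[0,\infty)$
\begin{multline}\label{main}
\|\bar\omega\|_{L^\infty L^2}+\|\varpi\omega_{\neq}\|_{L^\infty L^2}+\nu^{\frac12}\|\varpi\nabla\omega_{\neq}\|_{L^2L^2}\\
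+\nu^{\frac14}\|\varpi|D_x|^{\frac14}\omega_{\neq}\|_{L^2L^2}+\|\varpi|D_x|^{\frac12}u_{\neq}\|_{L^2L^2}\lesssim\eps .
\end{multline}
Moreover, for every $t\ge0$,
\begin{equation}\label{main2}
\varpi\|\omega_{\neq}(t)\|\lesssim\eps\Big(\frac1{1+\nu t^3}+\nu^{\frac3{10}}\Big),\qquad
\varpi\|u_{\neq}(t)\|\lesssim\eps\Big(\frac1{1+t}+\nu^{\frac3{10}}\Big).
\end{equation}
\end{theorem}

\begin{remark}
The quantities in \eqref{main} are those of \cite[Theorem 1.1]{Z}, measured in $L^2_x$ instead of being summed absolutely over the modes. We assume more regularity of the vorticity than \cite{Z}. We need neither its $H^6$ condition on the mean velocity nor a weight in $y$.
\end{remark}

\begin{remark}
Throughout the paper $R:=\eps\nu^{-1/3}$. The constants in the theorem do not depend on $R$, although $R$ may tend to infinity as $\nu\to0$. The nonlinear correction is bounded by $\e^{CR}\eps\nu^{1/3}$ up to logarithms, and \eqref{hyp} is the range in which $\e^{CR}$ is a small power of $1/\nu$. We do not prove instability at larger amplitudes, so the optimality of \eqref{hyp} remains open.
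\end{remark}

\section{Outline of the proof}

By approximation we may take the data in the Schwartz class. The vorticity is then smooth and rapidly decreasing in $y$. All the norms below are finite on bounded time intervals and depend continuously on the interval. Note that $\eps\lesssim c_*\nu^{1/4}$ and $R\lessapprox1$.

\subsection{Refined decomposition}

As in \cite{Z}, we include the heat evolution of the initial mean in the background and straighten the resulting shear. Put
\[
V^L=\e^{\nu t\p_y^2}\bar u_{1,\rm in},\qquad V=y^2+V^L,\qquad U=\bar u_1-V^L .
\]
Then
\begin{equation}\label{U}
\p_tU-\nu\p_y^2U=\overline{u_2\omega_{\neq}},\qquad U|_{t=0}=0 .
\end{equation}
Since $s>5/2$, we have $\|V_{yy}-2\|_{W^{1,\infty}}\lesssim\eps$ for all $t$. Let $y_c(t)$ be the critical point of $V$, let $\beta(t)=V(t,y_c)$, and set $Y=\Phi(t,y)=\sgn(y-y_c)\sqrt{V-\beta}$. With $y_\theta=y_c+\theta(y-y_c)$, Taylor's formula and $V_t=\nu(V_{yy}-2)$ give
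\[
\Phi_y=\frac{\frac12\int_0^1V_{yy}(y_\theta)\dd\theta}{\big(\int_0^1(1-\theta)V_{yy}(y_\theta)\dd\theta\big)^{1/2}},\qquad
2\Phi\Phi_t=\nu\big(V_{yy}(y)-V_{yy}(y_c)\big).
\]
Regarding $\rho:=\Phi_y$ as a function of $(t,Y)$, we obtain
\begin{equation}\label{rho}
\|\rho-1\|_{W^{1,\infty}}\lesssim\eps,\qquad\|\Phi_t\|_{L^\infty}\lesssim\nu\eps .
\end{equation}

Let $f$ be the function $\omega+\p_yV^L$ written in the variables $(x-\int_0^t\beta,\,Y)$. We call the first variable $x$ again. From now on $\nabla=(\p_x,\p_Y)$ and
\[
\Delta=\p_x^2+\p_Y^2,\qquad\tD=\p_x^2+(\rho\p_Y)^2,\qquad\{\psi,f\}=\psi_xf_Y-\psi_Yf_x .
\]
Then $f_0=-\p_yU$, and \eqref{eq} becomes
\begin{equation}\label{f}
\cL f=\cR f-U\p_xf-\rho\{\psi,f\},\qquad\psi=\tD^{-1}f_{\neq},
\end{equation}
where
\begin{align*}
\cL f&=\p_tf+Y^2\p_xf-2\p_x\Delta^{-1}f_{\neq}-\nu\Delta f,\\
\cR f&=\p_x(V_{yy}\tD^{-1}-2\Delta^{-1})f_{\neq}+\nu(\tD-\Delta)f-\Phi_t\p_Yf .
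\end{align*}
We have $\tD-\Delta=\p_Y(\rho^2-1)\p_Y-\rho\rho_Y\p_Y$. By \eqref{rho} and a Neumann series, on a mode $k\ne0$ and for $m\in\{-1,0\}$,
\begin{equation}\label{ell}
\|\tD^{-1}g\|_{H^{m+2}_\kappa}\lesssim\|g\|_{H^m_\kappa},\qquad
\|(\tD^{-1}-\Delta^{-1})g\|_{H^{m+2}_\kappa}\lesssim\eps\|g\|_{H^m_\kappa}.
\end{equation}
Consequently, for every $k\in\mathbb Z$,
\begin{equation}\label{R}
|\langle(\cR f)_k,g\rangle|\lesssim\eps\big(\nu\|f_k\|_{H^1_\kappa}\|g\|_{H^1_\kappa}+|k|\,\|f_k\|_{H^{-1}_\kappa}\|g\|_{H^{-1}_\kappa}\big).
\end{equation}

\subsection{Key ideas}

We use the quasilinear strategy of \cite{WZ2,CJWZ,LLY}. We write $f=f^L+w$, with $f^L$ a linear solution, and treat early, intermediate and late times separately. The dividing times are
\[
T_0=\nu^{-1/4},\qquad T_1=\nu^{-1/2}.
\]
The main term in the equation for $w$ is the echo term $-2tY\rho\,\phi_xf^L_x$, where $\phi$ is the stream function of the error. It has size $R$, so it cannot be absorbed. We use two of its properties.

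First, the echo produced by the mode $j$ of $\phi$ has size $R/|j|$ (Lemma \ref{Lecho}). To see this we use arctangent weights of the type found in \cite{Zi,BVW,WZ1}, here in the variable $Y^2$ on dyadic shells. This gain of one derivative also lets us combine the plain $L^2$ energy, in which transport cancels, with damping estimates at the level $H^{-1/2}_x$.

Second, an echo from the mode $j$ into a mode $k$ with $|k|\ge|j|$ is tilted in the direction in which the shear mixes it further. It therefore produces almost no velocity (Lemma \ref{Lout}). The proof rests on the observation that $\frac\pi2-\sgn(k)M$, with $M$ the multiplier of \cite{Z}, is an exact Lyapunov functional of the viscous equation. Only chains with decreasing $|k|$ remain, and they add up to $\sum_n(CR)^n/n!$. Near the Couette flow this is the cascade described in \cite{BM,DM,DZi}.

The decay of $f^L$ comes from a viscous form of the pseudo-conformal law \cite{GV}. This is an instance of the vector field method of \cite{WZZ,CJWZ}. Vector fields with complex coefficients adapted to the viscosity were used in \cite{CDG}.

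\section{Linear inviscid damping and enhanced dissipation}

On the mode $k\neq0$ the operator $\cL$ is
\[
\cL_k=\p_t+ikH_k+\nu\Lambda_{|k|}^2,\qquad H_k=Y^2+2\Lambda_{|k|}^{-2},
\]
and $\cL_0=\p_t-\nu\p_Y^2$. We work on a time interval $I$ with left endpoint $t_0$, and assume $|I|\le\nu^{-1}$ when $k=0$. Set
\[
\|f\|_{D_k}^2=\nu\|f\|^2_{L^2H^1_\kappa}+|k|\,\|f\|^2_{L^2H^{-1}_\kappa},\qquad
\|f\|_{X_k}=\|f\|_{L^\infty L^2}+\|f\|_{D_k}.
\]
A star denotes the dual norm for the pairing $\int_I\langle\cdot,\cdot\rangle\dd t$. Since $\|f\|^2\le\|f\|_{H^1_\kappa}\|f\|_{H^{-1}_\kappa}$ and $\nu^{2/3}|k|\le\max(\nu k^2,(\nu|k|)^{1/2})$, we have
\begin{equation}\label{ED}
\big((\nu|k|)^{1/2}+\nu^{2/3}|k|\big)\|f\|_{L^2L^2}^2\lesssim\|f\|_{D_k}^2 .
\end{equation}

\subsection{The one-sided dilation multiplier}

Let $A=i(Y\p_Y+\frac12)$ and $M=\arctan(A/4)$. After Fourier transform in $Y$, these are the operators of \cite{Z}. We use the following result from that paper.

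\begin{lemma}[{\cite[Lemmas 3.2, 3.3 and Proposition 3.1]{Z}}]\label{LZ}
The operator $M$ is bounded on $H^{\pm1}_\lambda$, uniformly in $\lambda\ge1$. For $f\in H^1$ one has $Mf=\int_0^\infty\e^{-4r}r^{-1}\sin(rA)f\,\dd r$, as an improper integral in $H^1$. There is $c_0>0$ such that, in the sense of forms,
\[
\langle i[H_k,M]f,f\rangle\ge c_0\|f\|^2_{H^{-1}_{\kappa}}\qquad(k\ne0,\ \ f,Yf\in L^2).
\]
\end{lemma}

\begin{lemma}
Let $k\ne0$, $\theta\ge\pi/2$ and $P_\theta=\theta-\sgn(k)M\ge0$. Then
\begin{equation}\label{Lyap}
\frac{\dd}{\dd t}\langle P_\theta f,f\rangle+(2\theta-\pi)\nu\|f\|^2_{H^1_\kappa}+c_0|k|\,\|f\|^2_{H^{-1}_\kappa}\le2\re\langle P_\theta\cL_kf,f\rangle .
\end{equation}
Moreover, for every $k\in\mathbb Z$,
\begin{equation}\label{X}
\|f\|_{X_k}\lesssim\|f(t_0)\|+\|\cL_kf\|_{X_k^*}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\p_Y\e^{irA}=\e^{-r}\e^{irA}\p_Y$, the integral formula gives $\p_YM=M_1\p_Y$, where the self-adjoint part of $M_1$ is
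\[
\int_0^\infty\e^{-4r}\cosh r\,\frac{\sin(rA)}r\dd r=\tfrac12\arctan\tfrac A3+\tfrac12\arctan\tfrac A5 .
\]
Hence $|\re\langle\Lambda_\kappa^2f,Mf\rangle|\le\frac\pi2\|f\|^2_{H^1_\kappa}$. Together with the commutator bound, this proves \eqref{Lyap}. For \eqref{X} take $\theta=\pi$, and use that $P_\pi\ge\pi/2$ is bounded on $X_k$. For $k=0$, \eqref{X} is the energy estimate for the heat equation.
\end{proof}

\subsection{Space-time estimates along moving frequencies}

Let $\sigma$ run over $\{\pm2^n:n\in\mathbb Z\}$, and put $S_\sigma=\{Y:\frac12<Y/\sigma<2\}$. Fix a real $\chi\in C_c^\infty(\frac12,2)$ such that $\chi_\sigma=\chi(\cdot/\sigma)$ satisfies $\sum_\sigma\chi_\sigma^2=1$ for $Y\ne0$. For an integer $j\neq0$ set
\[
\lambda_\sigma=|j|+|\sigma|^{-1},\qquad\vartheta_\sigma=\min(1,|j\sigma|)^{3/4},\qquad b_{k,j}=(1+|j|/\kappa)^{1/4},
\]
and define
\begin{align*}
\|f\|^2_{E_{k,j}}&=\int_I\sum_\sigma\vartheta_\sigma|j\sigma|\lambda_\sigma\big\|\chi_\sigma\e^{i(k-j)tY^2}f\big\|^2_{H^{-1}_{\lambda_\sigma}}\dd t,\\
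\|f\|_{\cX_k}&=\|f\|_{X_k}+\sup_{j\ne0}b_{k,j}^{-1}\|f\|_{E_{k,j}}.
\end{align*}
The supremum is at most $C\||Y|^{1/2}f\|_{L^2L^2}$, so it is finite for the functions we consider.

\begin{proposition}\label{Plin}
For every $k\in\mathbb Z$ we have $\|f\|_{\cX_k}\lesssim\|f(t_0)\|+\|\cL_kf\|_{\cX_k^*}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a multiplier.} Fix an increasing diffeomorphism $\mathsf z$ of $\mathbb R$ which equals $Y^2$ on $[\frac12,2]$ and is affine near $\pm\infty$. Let $\mathcal U_\sigma:L^2(\dd Y)\to L^2(\dd z)$ be the unitary change of variable $z=\sigma\mathsf z(Y/\sigma)$. On $S_\sigma$ we have $Y^2=\sigma z$. The operators $\mathcal U_\sigma^{\pm1}$ and $\chi_\sigma$ are bounded on $H^1_\lambda$ uniformly in $\lambda\gtrsim|\sigma|^{-1}$, and by duality also on $H^{-1}_\lambda$.

Fix $j\neq0$, write $l=k-j$ and $b=b_{k,j}$, and define the self-adjoint operator
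\[
B(t)=\sum_\sigma\vartheta_\sigma\sgn(j\sigma)\,\chi_\sigma\,\mathcal U_\sigma^*\arctan\Big(\frac{D_z+l\sigma t}{\lambda_\sigma}\Big)\mathcal U_\sigma\chi_\sigma,\qquad D_z=-i\p_z .
\]
It is bounded on $L^2$. Each shell meets only two others, so the bound on $H^1_{1/|\sigma|}$ gives
\[
\|\p_YBf\|^2\lesssim\sum_\sigma\vartheta_\sigma^2\big(\|f'\|^2_{L^2(S_\sigma)}+|\sigma|^{-1}\|f\|_{L^\infty}^2\big)\lesssim\|f'\|^2+|j|\,\|f\|^2_{L^\infty}\lesssim b^4\|f\|^2_{H^1_\kappa}.
\]
Thus $B$ has norm $O(b^2)$ on $H^{1}_\kappa$, and hence on $H^{-1}_\kappa$. Conjugating a term of $B$ by $\e^{i(k-j')tY^2}$ only translates its symbol. Therefore $B$ is uniformly bounded on every $E_{k,j'}$. In all, $B$ has norm $O(b^2)$ on $X_k$ and on $\cX_k$.

\emph{Step 2: the commutator.} From $i[z,m(D_z)]=-m'(D_z)$ we get
\[
B'+ik[Y^2,B]=-\sum_\sigma\vartheta_\sigma|j\sigma|\,\chi_\sigma\,\mathcal U_\sigma^*\frac{\lambda_\sigma}{\lambda_\sigma^2+(D_z+l\sigma t)^2}\,\mathcal U_\sigma\chi_\sigma .
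\]
The time integral of the corresponding quadratic form is comparable to $-\|f\|^2_{E_{k,j}}$. Integrate $\frac{\dd}{\dd t}\langle Bf,f\rangle$ over $I$. The boundary terms are $O(\|f\|^2_{L^\infty L^2})$. The nonlocal and viscous terms are $O(\|f\|_{D_k}\|Bf\|_{D_k})$. Dividing by $b^2$ and taking the supremum in $j$, we find
\begin{equation}\label{EX}
\|f\|_{\cX_k}^2\lesssim\|f\|_{X_k}^2+\|\cL_kf\|_{\cX_k^*}\|f\|_{\cX_k}.
\end{equation}

\emph{Step 3: duality.} Let $G$ be a test function with $\|G\|_{X_k^*}\le1$. Solve $\cL_k^*g=G$ backwards, with $g=0$ at the right endpoint of $I$. By time reversal, \eqref{X} gives $\|g\|_{X_k}\lesssim1$. Step 2 did not use the sign of the viscous term, so it applies to $g$ and gives $\|g\|_{\cX_k}\lesssim1$. Now
\[
\int_I\langle f,G\rangle\dd t=\langle f(t_0),g(t_0)\rangle+\int_I\langle\cL_kf,g\rangle\dd t .
\]
Hence $\|f\|_{X_k}\lesssim\|f(t_0)\|+\|\cL_kf\|_{\cX_k^*}$, and we conclude by \eqref{EX}.
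\end{proof}

The norm $E_{j,j}$ controls a weighted norm of the velocity. For $j\ne0$ let
\[
|\nabla_j\phi|^2=|\phi'|^2+j^2|\phi|^2,\qquad\|\phi\|^2_{Z_j}=|j|\int_I\int_{\mathbb R}(1+|jY|)|\nabla_j\phi|^2\dd Y\dd t .
\]

\begin{lemma}\label{LZj}
On a mode $j\ne0$,
\[
\|\tD^{-1}f\|_{Z_j}\lesssim\|f\|_{\cX_j},\qquad\|(\tD^{-1}-\Delta^{-1})f\|_{Z_j}\lesssim\eps\|f\|_{\cX_j}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf w=1+|jY|$ and $[\phi]^2=\int\mathsf w|\nabla_j\phi|^2\dd Y$. Since $|\mathsf w'|\le|j|$,
\[
-\re\langle\Delta\phi,\mathsf w\phi\rangle\ge\tfrac12[\phi]^2,\qquad|\langle(\tD-\Delta)\varphi,\mathsf w\phi\rangle|\lesssim\eps[\varphi][\phi].
\]
The function $1-\sum_{|j\sigma|\ge1}\chi_\sigma^2$ is supported in $|jY|\le2$ and has derivative $O(|j|)$. Splitting $\mathsf w\phi$ accordingly gives
\[
|\langle f,\mathsf w\phi\rangle|\lesssim[\phi]\Big(\|f\|^2_{H^{-1}_{|j|}}+\sum_{|j\sigma|\ge1}|j\sigma|\,\|\chi_\sigma f\|^2_{H^{-1}_{\lambda_\sigma}}\Big)^{1/2}.
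\]
The time integral of $|j|$ times the bracket is at most $\|f\|^2_{D_j}+\|f\|^2_{E_{j,j}}$. This proves the first bound, for both $\tD^{-1}$ and $\Delta^{-1}$. The difference $\phi=(\tD^{-1}-\Delta^{-1})f$ solves $\tD\phi=(\Delta-\tD)\Delta^{-1}f$. Hence $[\phi]\lesssim\eps[\Delta^{-1}f]$, which gives the second bound.
\end{proof}

\subsection{Pointwise decay}

From here until the end of Section \ref{s52} we assume $\nu\le\nu_0$, where $\nu_0>0$ is small and depends only on $s$. Put $\Theta=1+\nu t^3$.

\begin{proposition}\label{Pdec}
Let $1\le|l|\le\nu^{-1/4}$, $\cL_lg=0$ and $a=\|g(0)\|_{H^2_{|l|}}$. Set $h=\e^{iltY^2}g$ and $\varphi=-\Lambda_{|l|}^{-2}g$. For $0\le t\le t_l:=\frac12(\nu|l|)^{-1/2}$ and $r>0$,
\begin{gather}
l^2\Theta\|h\|+|l|\Theta^{1/2}\|h'\|+\|h''\|\lesssim a,\label{h}\\
\|lt\,h\|_{H^1(|Y|\ge r)}\lesssim a\,\nu^{-1/3}r^{-2/9},\label{tail}\\
\|\varphi\|_{H^1_{|l|}}+\|\varphi'\|_{L^\infty}+\langle t\rangle^{1/2}\|l\varphi\|_{L^\infty}+\|ltY\varphi\|\lesssim a\langle t\rangle^{-1}.\label{phi}
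\end{gather}
\end{proposition}

\begin{proof}
By conjugation we may take $l>0$. Write $\Lambda=\Lambda_l$. The energy identity gives $\|g(t)\|\le al^{-2}$.

\emph{Step 1: an almost commuting operator.} Let $\xi^2=4i\nu l$, $p=\cosh\xi t$ and $q=2l\xi^{-1}\sinh\xi t$. Then $p'=2i\nu q$ and $q'=2lp$, so $\Gamma=p\p_Y+iqY$ commutes with $\cL_l-2il\Lambda^{-2}$. Define
\[
J=-\Gamma^2+2q^2\Lambda^{-2}=-p^2\p_Y^2-ipq(2Y\p_Y+1)+q^2H_l .
\]
In $[\cL_l,J]$ the two terms containing $[Y^2,\Lambda^{-2}]$ cancel. Since $[\Lambda^{-2},Y\p_Y]=2\p_Y^2\Lambda^{-4}$, what remains is
\begin{equation}\label{J}
\cL_l(Jg)=8lpq(\p_Y^2\Lambda^{-4}+\Lambda^{-2})g=8l^3pq\,\Lambda^{-4}g .
\end{equation}
Let $\mathcal J=\sup_{[0,t_l]}\|Jg\|$.

For $0<t\le t_l$ we have $|\xi t|\le1$. Hence $|p|\lesssim1$, $|q|\approx lt$ and $|p/q-1/(2lt)|\lesssim\nu t$. Write $p/q=\alpha+i\mu$. Then
\[
(|q|^2\mu)'=\operatorname{Im}(p\bar q)'=2\nu|q|^2 .
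\]
It follows that $\mu\approx\nu t\lesssim1/(lt)$ and $\mu l^2\le C\nu^{1/8}\le\frac19$.

Let $G=\e^{-i\alpha\eta^2/2}\hat g(\eta)$, with the unitary Fourier transform, and let $W=2/(l^2+\eta^2)$. Under this transformation $J$ becomes $q^2\mathcal P$, where
\[
\mathcal P=-(\p_\eta+\mu\eta)^2+W=-\p_\eta^2+W-\mu(2\eta\p_\eta+1)-\mu^2\eta^2 .
\]

\emph{Step 2: decay of $\|g\|$.} Let $\mathfrak h=\|G'\|^2+\int W|G|^2=\re\langle\mathcal PG,G\rangle+\mu^2\|\eta G\|^2$. Using $\eta W'=-\eta^2W^2$ and $\eta^2W=2-l^2W$, we compute
\[
0\le\|G'+(\mu-W)\eta G\|^2=\mathfrak h+2\mu l^2\int W|G|^2+\mu^2\|\eta G\|^2-5\mu\|G\|^2 .
\]
The second term on the right is at most $\frac29\mathfrak h$. Therefore
\[
\mu^2\|\eta G\|^2\ge\tfrac94\mu\|G\|^2-\|\mathcal PG\|\|G\| .
\]
Insert this in $\frac12\frac{\dd}{\dd t}\|g\|^2\le-\nu\|\eta G\|^2$. The function $n=|q|^2\mu\|g\|$ then satisfies
\[
n'\le\frac\nu\mu\big(2n-\tfrac94n+\mathcal J\big),\qquad n(0)=0 .
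\]
Thus $n\le4\mathcal J$, that is, $\mu\|G\|\le4|q|^{-2}\mathcal J$.

\emph{Step 3: decay of $\|\varphi\|$.} Integration by parts gives
\begin{align*}
\re\langle\mathcal PG,WG\rangle={}&\int W\big|G'-\tfrac12\eta WG\big|^2+\int\frac{4l^2+2\eta^2}{(l^2+\eta^2)^3}|G|^2\\
&+\mu\int\eta W'|G|^2-\mu^2\int\eta^2W|G|^2 .
\end{align*}
The second integral is at least $\frac12\|WG\|^2$. Also $|\eta W'|\le2W$ and $\eta^2W\le2$. With Step 2 we obtain
\begin{equation}\label{WG}
\|WG\|+\|W^{1/2}G'\|\lesssim\|\mathcal PG\|+\mu\|G\|\lesssim(lt)^{-2}\mathcal J .
\end{equation}
Let $F$ be the right side of \eqref{J}, and let $K\ge1$. For $t\le Kl$ we have $\|F\|\lesssim tal^{-2}$, so this part has $L^1L^2$ norm $O(K^2a)$. For $t\ge Kl$, \eqref{WG} gives $\|F\|_{H^1_l}\lesssim l\mathcal J/t$, so this part has $X_l^*$ norm $O(K^{-1/2}\mathcal J)$. Taking $K$ large in \eqref{X}, we get $\mathcal J\lesssim a$.

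\emph{Step 4: conclusion.} We now know that $\|(\p_\eta+\mu\eta)^2G\|+\mu\|G\|\lesssim a(lt)^{-2}$. The operator $\p_\eta+\mu\eta$ is the annihilation operator of a harmonic oscillator. An expansion in Hermite functions therefore gives
\[
\|(\mu\eta)^m\p_\eta^{m'}G\|\lesssim\mu^{\frac{m+m'}2-1}a(lt)^{-2}\qquad(m+m'\le2).
\]
Under $g\mapsto G$, the field $\Gamma_0=\p_Y+2iltY$ becomes $-2lt(\p_\eta+i\alpha_1\eta)$, where $\alpha_1=\alpha-1/(2lt)=O(\mu)$. Multiplication by $Y$ becomes $i(\p_\eta+i\alpha\eta)$. Together with \eqref{WG}, this yields
\[
\|h\|\lesssim\frac a{l^2\nu t^3},\quad\|h''\|=\|\Gamma_0^2g\|\lesssim a,\quad\|Yh\|\lesssim\frac a{l^3(\nu t^3)^{3/2}},\quad\|\Lambda^{-1}\Gamma_0g\|\lesssim\frac a{lt}.
\]
Now \eqref{h} follows from $\|h'\|^2\lesssim\|h\|\|h''\|$. The same inequality on half-lines gives
\[
\|lh\|_{H^1(|Y|\ge r)}\lesssim a\min\big(1,r^{-1/2}(\nu t^3)^{-3/4}\big),
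\]
and \eqref{tail} follows on multiplying by $t$ and maximizing.

By \eqref{WG}, $\|\varphi\|\lesssim a(l\langle t\rangle)^{-2}$. Hence $\|\varphi\|_{H^1_l}\le(\|\varphi\|\|g\|)^{1/2}\lesssim al^{-2}\langle t\rangle^{-1}$, and interpolation bounds $\|l\varphi\|_{L^\infty}$. The commutators $[Y,\Lambda^{-2}]$ and $[Y,\p_Y\Lambda^{-2}]$ have symbols $O(W)$, so
\[
\|\Gamma_0\varphi\|+\|\Gamma_0\varphi'\|\lesssim\|\Lambda^{-1}\Gamma_0g\|+lt\|\varphi\|\lesssim a\langle t\rangle^{-1}.
\]
Finally, $2iltY\varphi=\Gamma_0\varphi-\varphi'$ and $\|\varphi'\|^2_{L^\infty}\le\|\varphi'\|\|\Gamma_0\varphi'\|$. This proves \eqref{phi}.
\end{proof}

\section{Linear estimates for the echo operator}

\subsection{The approximate solution}

For $1\le|l|\le\nu^{-1/4}$ let $g_l$ solve $\cL_lg_l=0$ with $g_l(0)=f_l(0)$. Let $a_l$ and $h_l$ be as in Proposition \ref{Pdec}, and set them equal to zero for all other $l$. By \eqref{rho}, $\sum|l|^{2s-4}a_l^2\lesssim\eps^2$. Since $s>5/2$,
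\begin{equation}\label{al}
\sum_la_l+\Big(\sum_{l\neq0}|l|\log(\e|l|)\,a_l^2\Big)^{1/2}\lesssim\eps .
\end{equation}
Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Define
\[
f^L=\sum_l\zeta(t/t_l)g_l\e^{ilx},\qquad\psi^L=\Delta^{-1}f^L,\qquad\Gamma_0=\p_Y+2tY\p_x .
\]
Then $f^L=0$ for $t\ge T_1$. Propositions \ref{Plin} and \ref{Pdec} give
\begin{gather}
\sum_l\|f^L_l\|_{\cX_l}+\Theta\|f^L\|+\Theta^{\frac12}\big(\|f^L_x\|_{L^\infty}+\|(f^L_x,\Gamma_0f^L)\|_{L^\infty_xL^2_Y}\big)\lesssim\eps,\label{fL}\\
\|\nabla\psi^L\|+\|\psi^L_Y\|_{L^\infty}+\langle t\rangle^{\frac12}\|\psi^L_x\|_{L^\infty}+\|tY\psi^L_x\|\lesssim\eps\langle t\rangle^{-1}.\label{pL}
\end{gather}
On the support of $\zeta'(t/t_l)$ we have $\|g_l\|\lesssim\nu^{1/2}a_l$. We also have the identity
\begin{equation}\label{br}
\{\phi,f^L\}=\phi_x\Gamma_0f^L-\phi_Yf^L_x-2tY\phi_xf^L_x .
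\end{equation}
Therefore
\begin{equation}\label{res}
\|f(0)-f^L(0)\|+\|\cL f^L\|_{L^1L^2}\lesssim\eps\nu^{1/2},\qquad\|\{\psi^L,f^L\}\|\lesssim\eps^2\langle t\rangle^{-1}.
\end{equation}

\subsection{A single echo}

Define $\cK\phi=-2tY\rho\,\phi_xf^L_x$. In this section $l$ always stands for $k-j$. Then $(\cK\phi)_k=\sum_{j\ne0}\cK_{k,j}\phi_j$, where
\[
\cK_{k,j}\phi=jY\,m_l\,\phi\,\e^{-iltY^2},\qquad m_l=2lt\rho\,\zeta(t/t_l)h_l .
\]
By \eqref{h}, on $I$ we have $\|m_l\|_{H^1}\lesssim\tau a_l$, where $\tau=\min(\sup I,\nu^{-1/3})$. Put
\[
N=\nu^{-1/80},\qquad\cK^\flat=\sum_{1/N\le|\sigma|\le N}\chi_\sigma^2\,\cK .
\]
Let $Z_j^\flat$ be the seminorm $Z_j$ with the integral restricted to $|Y|\le2N$. We sum over the modes as follows:
\[
\sX(w)^2=\sum_k\frac{\|w_k\|^2_{\cX_k}}\kappa,\qquad\sF(F)^2=\sum_k\frac{\|F_k\|^2_{\cX_k^*}}\kappa,\qquad\sZ(\phi)^2=\sum_{j\ne0}\frac{\|\phi_j\|^2_{Z_j}}{|j|}.
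\]
We define $\sZ^\flat$ in the same way from $Z_j^\flat$. Note that $\sF(F)\lesssim\|F\|_{L^1L^2}$, and that these quantities decrease when $I$ is replaced by a subinterval.

\begin{lemma}\label{Lecho}
For $k\in\mathbb Z$ and $j\ne0$,
\begin{equation}\label{K1}
\|\cK_{k,j}\phi\|_{\cX_k^*}\lesssim\tau a_l\,b_{k,j}|j|^{-1}\|\phi\|_{Z_j}.
\end{equation}
Moreover,
\begin{equation}\label{K2}
\Big(\sum_k\kappa\|(\cK\phi)_k\|^2_{\cX_k^*}\Big)^{1/2}\lesssim\eps\tau\,\sZ(\phi).
\end{equation}
Both bounds hold for $\cK^\flat$, with $Z_j^\flat$ and $\sZ^\flat$ on the right. Finally,
\begin{equation}\label{K3}
\sF\big((\cK-\cK^\flat)\phi\big)\lesssim RN^{-1/8}\sZ(\phi).
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\ge1$, multiplication by $m$ has norm $O(\|m\|_{H^1})$ on $H^1_\lambda$. Hence
\[
|\langle\chi_\sigma^2\cK_{k,j}\phi,g\rangle|\lesssim\tau a_l|j\sigma|\,\|\chi_\sigma\phi\|_{H^1_{\lambda_\sigma}}\|\chi_\sigma\e^{iltY^2}g\|_{H^{-1}_{\lambda_\sigma}} .
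\]
By the Cauchy--Schwarz inequality, a set of shells contributes to the $\cX_k^*$ norm at most $C\tau a_lb_{k,j}(\int_I\sum_\sigma d_\sigma\,\dd t)^{1/2}$, where the sum is over that set and
\[
d_\sigma=\frac{|j|\sigma^2}{\vartheta_\sigma(1+|j\sigma|)}\|\chi_\sigma\phi\|^2_{H^1_{\lambda_\sigma}}\lesssim
\begin{cases}
\int_{S_\sigma}|Y||\nabla_j\phi|^2,&|j\sigma|\ge1,\\[1mm]
|j|^{-1}|j\sigma|^{1/4}\int_{-2}^2|\nabla_j\phi|^2,&|j\sigma|<1 .
\end{cases}
\]
In the second case we used $\|\phi\|^2_{L^\infty(-2,2)}\lesssim|j|^{-1}\int_{-2}^2|\nabla_j\phi|^2$. Summation in $\sigma$ proves \eqref{K1} and its version for $\cK^\flat$.

For \eqref{K2} we must bound on $\ell^2$ the matrix with entries
\[
(\kappa/|j|)^{1/2}b_{k,j}a_l\lesssim a_l+a_l(|l|/|j|)^{1/2}\mathbf 1_{|j|\le|l|}.
\]
By \eqref{al}, the first term is a convolution of norm $O(\eps)$, and the second has Hilbert--Schmidt norm $O(\eps)$.

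For $\cK-\cK^\flat$, we claim that \eqref{K1} holds with $\tau$ replaced by $\nu^{-1/3}(|j|/N)^{1/8}$. This is clear if $|j|\ge N$. If $|j|<N$, the shells $|\sigma|<1/N$ gain $(|j|/N)^{1/8}$ from the second case above. The shells $|\sigma|>N$ gain $N^{-2/9}$ by \eqref{tail}. This proves the claim. Since $(\kappa|j|)^{-1/2}b_{k,j}|j|^{1/8}\lesssim1$, Young's inequality gives \eqref{K3}.
\end{proof}

The next lemma shows that an echo which does not lower the horizontal frequency generates almost no velocity.

\begin{lemma}\label{Lout}
Let $I=[T_0,T]\subset[T_0,T_1]$ and $0<|j|\le|k|$. If $\cL_kz=\cK^\flat_{k,j}\phi$ and $z(T_0)=0$, then
\[
|k|^{-1/2}\|\tD^{-1}z\|_{Z_k^\flat}\lesssim\nu^{1/80}\,\nu^{-1/3}a_l\|\phi\|_{Z_j^\flat}.
\]
\end{lemma}

\begin{proof}
By conjugation we may take $k>0$. We may also assume $l\ne0$, and then $l\ge1$. Let $r=\nu^{-1/3}a_l\|\phi\|_{Z_j^\flat}$ and write $F=\cK^\flat_{k,j}\phi=\e^{-iltY^2}G$. The function $G$ is supported in $\frac1{2N}\le|Y|\le2N$. By its definition, Proposition \ref{Plin} and \eqref{K1},
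\begin{equation}\label{Gz}
\|G\|_{L^2H^1}\lesssim N|j|^{1/2}r,\qquad\|z\|_{L^\infty L^2}\lesssim|j|^{-1}r .
\end{equation}

We show that $F$ lies where $A$ is large and positive. Set
\[
\Omega=2lt\min\big(\max(Y^2,(2N)^{-2}),(2N)^2\big),\qquad n=\frac{lt}{8N^2}.
\]
Then $\Omega\ge4n$ and $(A-\Omega)F=\e^{-iltY^2}AG$. Also $\|[A,\Omega]\|=\|Y\Omega'\|_{L^\infty}\lesssim nN^4$.

Let $\Pi=\pi_0(A/n)$, where $0\le\pi_0\le1$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. Writing $\Pi$ through the group $\e^{i\theta A}$ gives $\|[\Pi,\Omega]\|\lesssim n^{-1}\|[A,\Omega]\|\lesssim N^4$. Therefore
\[
2n\|\Pi F\|^2\le\langle(\Omega-A)\Pi F,\Pi F\rangle\lesssim\big(\|AG\|+N^4\|G\|\big)\|\Pi F\| .
\]
For real $\xi$ we have $0\le\frac\pi2-\arctan\frac\xi4\le\pi\,\pi_0(\xi/n)+4/n$. It follows that
\[
\|P_{\pi/2}F\|\lesssim N^6t^{-1}\|G\|_{H^1}.
\]
Now \eqref{Lyap} with $\theta=\pi/2$ and \eqref{Gz} give
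\[
k\|z\|^2_{L^2H^{-1}_k}\lesssim\|P_{\pi/2}F\|_{L^1L^2}\|z\|_{L^\infty L^2}\lesssim N^7T_0^{-1/2}r^2 .
\]
By \eqref{ell}, $\|\tD^{-1}z\|^2_{Z_k^\flat}\lesssim Nk^2\|z\|^2_{L^2H^{-1}_k}$. Since $N^4T_0^{-1/4}=\nu^{1/80}$, the lemma follows.
\end{proof}

\subsection{Summation of the cascade}

\begin{proposition}\label{Pcas}
There is $C_1$, depending only on $s$, with the following property. Suppose that on $I=[T_0,T]\subset[T_0,T_1]$
\[
\cL w=-\cK^\flat\phi+F,\qquad\phi=\tD^{-1}w_{\neq}+\phi^0 .
\]
Then
\[
\sX(w)\lessapprox\e^{C_1R}\big(\|w(T_0)\|+\sF(F)+\sZ(\phi^0)+\nu^{1/80}\sZ(\phi)\big).
\]
\end{proposition}

\begin{proof}
Call the bracket $D$. For $k\ne0$ and $n\ge1$ put
\[
y_k=|k|^{-1/2}\|\phi_k\|_{Z_k^\flat},\qquad\mathsf y_n=\Big(\sum_{|k|\ge n}y_k^2\Big)^{1/2}.
\]
Split $w_k$ into the solution generated by $w_k(T_0)$ and $F_k$, and the solutions generated by the terms $\cK^\flat_{k,j}\phi_j$. Proposition \ref{Plin} and Lemmas \ref{LZj} and \ref{Lecho} give $y_k\le d_k+\sum_jA_{k,j}y_j$, where $\|d\|_{\ell^2}\lesssim D$ and
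\[
A_{k,j}\lesssim\nu^{-1/3}a_l\,\frac{b_{k,j}}{|kj|^{1/2}}\le\nu^{-1/3}a_l\Big(\frac1{|j|}+\frac1{|k|}\Big).
\]
When $|j|\le|k|$, Lemma \ref{Lout} also gives $A_{k,j}\lesssim\nu^{1/80}|j|^{1/2}\nu^{-1/3}a_l$.

Let $|k|\ge n$. We use the second bound for $|j|\le n$ and the first for $|j|>n$. Young's inequality and \eqref{al} give
\[
\mathsf y_n\le C(1+Rn^{1/2})D+\frac{C_1R}n\,\mathsf y_{n+1}.
\]
Let $n_0=\lfloor2C_1R\rfloor+1$ and $D'=C(1+Rn_0^{1/2})D\lessapprox D$. Since $\mathsf y_{n_0+1}\le\mathsf y_{n_0}$, we get $\mathsf y_{n_0}\le2D'$. Iterating from $n_0$ down to $1$, we find
\[
\sZ^\flat(\phi)=\mathsf y_1\le2D'\sum_{n\ge0}\frac{(C_1R)^n}{n!}=2\e^{C_1R}D' .
\]
Finally, $\sX(w)\lesssim D+R\,\sZ^\flat(\phi)$ by Proposition \ref{Plin} and \eqref{K2}.
\end{proof}

\section{Nonlinear stability}

\subsection{Quadratic estimates}

We introduce
\begin{align*}
\sE(w)&=\|w\|_{L^\infty L^2}+\nu^{1/2}\|\nabla w\|_{L^2L^2},\\
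\|\phi\|_*&=\nu^{1/8}\|\nabla\phi\|_{L^2_{t,x}L^\infty_Y}+\nu^{1/2}\|\nabla\phi\|_{L^2L^\infty}.
\end{align*}
The next lemma holds for all $0<\nu\le1$.

\begin{lemma}\label{Lq}
{\rm(i)} Suppose that $\sE(w)\le\Xi$, and that either $\sX(w)\le\Xi$ or $|I|\le T_0$. Then
\begin{multline*}
\nu^{\frac12}\|w_{\neq}\|^2_{L^2L^2}+\nu^{\frac14}\int_I\|w_{\neq}\|_{H^{-1}}\|w_{\neq}\|\dd t\\
+\nu^{\frac14}\sum_{k\ne0}\|w_k\|^2_{D_k}+\|\tD^{-1}w_{\neq}\|_*^2\lesssim\Xi^2,
\end{multline*}
and $\|(\tD^{-1}-\Delta^{-1})w_{\neq}\|_*\lesssim\eps\Xi$.

{\rm(ii)} For real functions,
\begin{align}
\sF(\rho\p_xF_1+\rho\p_YF_2)&\lesssim\nu^{-1/3}\|F_1\|_{L^2L^2}+\nu^{-1/2}\|F_2\|_{L^2L^2},\label{div}\\
\sF(\rho\{\phi,w\})&\lessapprox\nu^{-5/8}\|\phi\|_*\sE(w),\label{quad}\\
|\langle\rho\{\phi,w\},w\rangle|&\lesssim\eps\|\phi_x\|_{L^\infty}\|w\|^2.\label{skew}
\end{align}
\end{lemma}

\begin{proof}
(i) If $|I|\le T_0$, the first two terms are bounded using $\|w\|^2_{L^2L^2}\le\nu^{-1/4}\Xi^2$. Otherwise we use $\|w_{\neq}\|_{L^2H^{-1}}\lesssim\sX(w)$ and $\|w_{\neq}\|^2\lesssim\|w_{\neq}\|_{H^{-1}}\|\nabla w\|$. The third term is controlled by $\sE(w)$ and the second term. The bounds in $\|\cdot\|_*$ follow from \eqref{ell} and
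\[
\|\nabla\phi\|^2_{L^2_xL^\infty_Y}\lesssim\|\nabla\phi\|\|\nabla^2\phi\|,\qquad\|\nabla\phi_{\neq}\|_{L^\infty}\lesssim\sum_{k\ne0}|k|^{-1/2}\|\phi_k\|_{H^2_\kappa}.
\]

(ii) Estimate \eqref{div} follows by duality from \eqref{ED} and \eqref{rho}.

Every Fourier coefficient of $\rho\{\phi,w\}$ has $L^1L^2$ norm at most
\[
C\|\nabla\phi\|_{L^2_{t,x}L^\infty_Y}\|\nabla w\|_{L^2L^2}\lesssim\nu^{-5/8}\|\phi\|_*\sE(w).
\]
Summing with the weight $1/\kappa$ over $|k|\le1/\nu$ costs a logarithm. For $|k|>1/\nu$ we write $\{\phi,w\}=\p_Y(\phi_xw)-\p_x(\phi_Yw)$ and use $(\kappa\nu)^{-1/2}\le1$. These modes contribute at most $C\|w\nabla\phi\|_{L^2L^2}\lesssim\nu^{-1/2}\|\phi\|_*\sE(w)$. This proves \eqref{quad}.

Finally, $\langle\rho\{\phi,w\},w\rangle=-\frac12\int\rho_Y\phi_xw^2$, which gives \eqref{skew}.
\end{proof}

\subsection{The interval $[0,T_1]$}\label{s52}

Put $w=f-f^L$ and $\phi=\psi-\psi^L$. Then $\phi=\tD^{-1}w_{\neq}+\phi^0$, where $\phi^0=(\tD^{-1}-\Delta^{-1})f^L$. By \eqref{fL} and Lemmas \ref{LZj} and \ref{Lq},
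\begin{equation}\label{p0}
\sZ(\phi^0)+\|\phi^0\|_*\lesssim\eps^2,\qquad\sZ(\phi)\lesssim\sX(w)+\eps^2 .
\end{equation}
By \eqref{f} and \eqref{br},
\begin{equation}\label{w}
\cL w=-\cK\phi-\rho\{\psi^L,w\}-Q+\cR f+G,
\end{equation}
where
\begin{align*}
Q&=\rho\{\phi,w\}+U\p_xw,\\
G&=-\cL f^L-\rho\{\psi^L,f^L\}-\rho(\phi_x\Gamma_0f^L-\phi_Yf^L_x)-Uf^L_x .
\end{align*}
For $T\le T_1$ define
\[
\Xi=\Xi(T)=\Xi_0+\sE_{[0,T]}(w)+\sX_{[\min(T,T_0),T]}(w),\qquad\Xi_0=\eps\nu^{1/3},
\]
where subscripts indicate the time interval. Note that $\eps^2\lessapprox\Xi_0$.

\begin{proposition}\label{Pmid}
If $c_*$ and $\nu_0$ are small enough, then
\[
\Xi(T_1)+\|U\|_{L^\infty(0,T_1;L^2)}\le\eps\nu^{31/96}.
\]
\end{proposition}

\begin{proof}
By \eqref{res}, $\Xi(0)\lesssim\Xi_0$. Also $\eps\nu^{31/96}\le\frac12\nu^{31/48}$ for small $\nu_0$. By continuity, it suffices to prove the bound on $[0,T]$ under the assumption
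\begin{equation}\label{boot}
\Xi\le\nu^{31/48}.
\end{equation}

\emph{Step 1: the mean flow and the remainders.} We apply Lemma \ref{Lq}(i) before and after $T_0$. With \eqref{p0} and \eqref{fL} it gives
\[
\|\phi\|_*\lessapprox\Xi,\qquad\|f_{\neq}\|_{L^2L^2}\lesssim\eps\nu^{-1/6}+\nu^{-1/4}\Xi\lessapprox\nu^{1/6}.
\]
By \eqref{U} and \eqref{pL},
\begin{equation}\label{Ub}
\|U\|_{L^\infty L^2}\lesssim\|\psi^L_x\|_{L^1L^\infty}\|f\|_{L^\infty L^2}+\nu^{-\frac18}\|\phi\|_*\|f_{\neq}\|_{L^2L^2}\lessapprox\Xi_0+\nu^{\frac1{24}}\Xi .
\end{equation}
Since $\p_yU=-w_0$, it follows that $\|U\|_{L^\infty L^\infty}\lessapprox\Xi$.

By \eqref{fL}, $\|(f^L_x,\Gamma_0f^L)\|_{L^2_tL^\infty_xL^2_Y}\lesssim\eps\nu^{-1/6}$ and $\|f^L_x\|_{L^1L^\infty}\lesssim R$. Together with \eqref{res} and \eqref{Ub}, this gives
\begin{equation}\label{Gb}
\|G\|_{L^1L^2}\lessapprox\Xi_0+\nu^{1/24}\Xi .
\end{equation}
We apply \eqref{quad} to the first term of $Q$, and \eqref{div} to $U\p_xw=\p_x(Uw_{\neq})$. By \eqref{boot},
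\begin{equation}\label{Qb}
\sF(Q)\lessapprox(\nu^{-5/8}+\nu^{-7/12})\Xi^2\lesssim\nu^{1/48}\Xi .
\end{equation}
On any subinterval, \eqref{R} gives
\begin{equation}\label{Rb}
\sF(\cR f)\lesssim\eps\big(\eps+\sX(w)\big).
\end{equation}

\emph{Step 2: the energy.} Pair \eqref{w} with $w$. The term $U\p_xw$ drops out. By \eqref{skew} and $\|w\|_{L^2L^2}\le\nu^{-1/4}\Xi$, the two brackets contribute $\lessapprox\eps^2\Xi^2+\eps\nu^{-3/4}\Xi^3$. By \eqref{R},
\begin{equation}\label{Rw}
|\langle\cR f,w\rangle|\lesssim\eps\big(\nu\|f\|_{H^1}\|w\|_{H^1}+\|f_{\neq}\|_{H^{-1}}\|w_{\neq}\|\big).
\end{equation}
By \eqref{fL}, \eqref{pL} and Lemma \ref{Lq}(i), the time integral of \eqref{Rw} is $\lessapprox\eps^2\Xi+\eps\nu^{-1/4}\Xi^2$. With \eqref{Gb} we obtain, for $t\le T$,
\begin{equation}\label{en}
\sE_{[0,t]}(w)^2\lessapprox\Xi_0\Xi+\nu^{1/24}\Xi^2+\sup_{t'\le t}\Big|\int_0^{t'}\langle\cK\phi,w\rangle\dd t\Big| .
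\end{equation}
On any subinterval $I$, \eqref{K2} and \eqref{p0} give
\begin{equation}\label{Kw}
\Big|\int_I\langle\cK\phi,w\rangle\dd t\Big|\lesssim\eps\min(\sup I,\nu^{-1/3})\big(\sX_I(w)+\eps^2\big)\sX_I(w).
\end{equation}

\emph{Step 3: early times.} Let $p(t)=\|\rho\{\psi^L,w\}\|$, so that $p\lesssim\eps\langle t\rangle^{-1}\|\nabla w\|$. Choose $0=s_0<\dots<s_n=\min(T,T_0)$ such that the integral of $p$ over $I_i=[s_i,s_{i+1}]$ equals $\Xi$ for $i\le n-2$ and is at most $\Xi$ for $i=n-1$. Then
\[
\sum_{i=1}^ns_i\le2T_0+\Xi^{-1}\int_0^{s_n}t\,p(t)\dd t\lesssim T_0+\eps\nu^{-1/2}T_0^{1/2}.
\]
Apply Proposition \ref{Plin} to \eqref{w} on $I_i$. By \eqref{K2} and \eqref{Gb}--\eqref{Rb},
\[
\sX_{I_i}(w)\lessapprox\Xi+\eps T_0\,\sX_{I_i}(w).
\]
Since $\eps T_0\lessapprox\nu^{1/12}$, we get $\sX_{I_i}(w)\lessapprox\Xi$. Summing \eqref{Kw} over the intervals, we find for $t'\le s_n$
\begin{equation}\label{early}
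\Big|\int_0^{t'}\langle\cK\phi,w\rangle\dd t\Big|\lessapprox\big(\eps T_0+\eps^2\nu^{-5/8}\big)\Xi^2\lessapprox\nu^{1/24}\Xi^2 .
\end{equation}
By \eqref{en},
\[
\sE_{[0,s_n]}(w)\lessapprox d:=(\Xi_0\Xi)^{1/2}+\nu^{1/640}\Xi .
\]
If $T\le T_0$, this already gives $\Xi\lessapprox d$.

\emph{Step 4: the echo regime.} Let $T>T_0$ and $I=[T_0,T]$. By \eqref{div} and \eqref{pL},
\[
\sF(\rho\{\psi^L,w\})\lesssim\eps\big(\nu^{-1/3}T_0^{-1/2}+\nu^{-1/2}T_0^{-1}\big)\Xi\lessapprox\nu^{1/12}\Xi .
\]
By \eqref{K3} and \eqref{p0}, $\sF((\cK-\cK^\flat)\phi)\lessapprox\nu^{1/640}\Xi$. In view of \eqref{Gb}--\eqref{Rb}, equation \eqref{w} therefore has the form required in Proposition \ref{Pcas}, with $\sF(F)\lessapprox d$. Hence $\sX_I(w)\lessapprox\e^{C_1R}d$. By \eqref{en}, \eqref{Kw} and \eqref{early}, the same bound holds for $\sE_{[0,T]}(w)$.

In both cases we have shown that
\[
\Xi\lessapprox\e^{C_1R}\big((\Xi_0\Xi)^{1/2}+\nu^{1/640}\Xi\big).
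\]
Choose $c_*\le1/(1000C_1)$, so that $\e^{C_1R}\le(\e/\nu)^{1/1000}$. For small $\nu_0$ the last term is absorbed, and
\[
\Xi\lessapprox\e^{2C_1R}\,\Xi_0\lesssim\eps\nu^{\frac13-\frac1{500}}.
\]
Since $\frac{31}{96}=\frac13-\frac1{96}$, this estimate and \eqref{Ub} prove the proposition.
\end{proof}

\subsection{Late times and proof of the theorem}

\begin{proposition}\label{Plate}
There are $c_1,\delta>0$ such that the following holds for all $0<\nu\le1$, provided $c_*$ is small. Suppose that
\[
\Xi_1:=\|f(T)\|+\|U(T)\|\le c_1\nu^{31/48}
\]
for some $T\ge0$. Then $z=\e^{\delta\nu^{1/2}(t-T)}f_{\neq}$ satisfies $\sE(z)+\sX(z)\lesssim\Xi_1$ on $[T,\infty)$.
\end{proposition}

\begin{proof}
Let $\phi=\tD^{-1}z$. By \eqref{f},
\[
\cL z=\delta\nu^{1/2}z+\cR z-U\p_xz-(\rho\{\phi,f\})_{\neq}.
\]
On a bounded interval $[T,T']$ put $\Xi=\sE(z)+\sX(z)+\sE(f_0)+\|U\|_{L^\infty L^2}$. Then $\sE(f)+\|U\|_{L^\infty L^\infty}\lesssim\Xi$, and Lemma \ref{Lq}(i) gives $\|\psi\|_*\le\|\phi\|_*\lesssim\Xi$.

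Proposition \ref{Plin}, with \eqref{ED}, \eqref{R}, \eqref{div} and \eqref{quad}, yields
\[
\sX(z)\lesssim\Xi_1+(\delta+\eps)\Xi+\log^C(\e/\nu)\,\nu^{-5/8}\Xi^2 .
\]
For the energy we write $\{\phi,f\}=\{\psi,z\}+\phi_x\p_Yf_0$. The last term has $L^1L^2$ norm $O(\nu^{-5/8}\Xi^2)$. Using \eqref{skew} for the first term and \eqref{Rw} for $\cR z$, we get
\[
\sE(z)^2\lesssim\Xi_1^2+(\delta+\eps\nu^{-1/4})\Xi^2+(\eps\nu^{-3/4}+\nu^{-5/8})\Xi^3 .
\]
The $L^2$ and $\dot H^1$ energy estimates for \eqref{U} give
\[
\|U\|_{L^\infty L^2}+\sE(f_0)\lesssim\Xi_1+\|\overline{\psi_xf_{\neq}}\|_{L^1L^2}+\nu^{-\frac12}\|\overline{\psi_xf_{\neq}}\|_{L^2L^2}\lesssim\Xi_1+\nu^{-\frac58}\Xi^2 .
\]
Recall that $\eps\nu^{-1/4}\lesssim c_*$. For small $\delta$ and $c_*$, the three estimates give $\Xi\lesssim\Xi_1+\nu^{-31/48}\Xi^2$. If $c_1$ is small, continuity in $T'$ gives $\Xi\lesssim\Xi_1$ for every $T'$.
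\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
The enstrophy identity for \eqref{eq} gives $\|\bar\omega(t)\|\lesssim\eps$. By \eqref{rho} and \eqref{ell}, the change of variables preserves the $L^2$ and $H^1$ norms up to constants, and $\|u_k\|\lesssim\|f_k\|_{H^{-1}_\kappa}$ for $k\ne0$. In view of \eqref{ED}, the other terms of \eqref{main} are bounded by a constant times
\begin{equation}\label{last}
\sE(\varpi f_{\neq})+\Big(\sum_{k\ne0}\|\varpi f_k\|^2_{D_k}\Big)^{1/2}.
\end{equation}

Let $\nu\le\nu_0$. On $[0,T_1]$ we have $\varpi\lesssim1$ and $f=f^L+w$. By \eqref{fL}, Proposition \ref{Pmid} and Lemma \ref{Lq}(i), the quantity \eqref{last} on this interval is
\[
\lesssim\eps+\nu^{-1/8}\eps\nu^{31/96}\lesssim\eps .
\]
The bounds \eqref{main2} on $[0,T_1]$ follow from \eqref{fL}, \eqref{pL} and $\|w(t)\|\le\eps\nu^{31/96}\le\eps\nu^{3/10}$.

At $t=T_1$ we have $f=w$. After decreasing $\nu_0$, Proposition \ref{Plate} applies with $T=T_1$ and $\Xi_1\le\eps\nu^{31/96}$. Together with Lemma \ref{Lq}(i), it bounds \eqref{last} by $C\eps$ on $[T_1,\infty)$ and gives \eqref{main2} there.

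Finally, let $\nu_0<\nu\le1$. Decreasing $c_*$ once more, which does not affect $\nu_0$, we may apply Proposition \ref{Plate} with $T=0$ and $\Xi_1\lesssim\eps$. Since $\nu\approx1$ in this range, \eqref{main} and \eqref{main2} follow.
\end{proof}

\end{document}
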